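\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SAO}{\mathrm{SAO}_\beta}

\title{Edge universality for convex multi-matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}

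\begin{document}
\maketitle

\begin{abstract}
We prove Tracy--Widom universality for multi-matrix models with any uniformly convex polynomial potential, with no smallness condition on the interaction. After centering and scaling, the top eigenvalues of each matrix converge to the spectrum of the Stochastic Airy Operator, and different matrices have independent limits. The proof needs only conjugation invariance and two-sided Hessian bounds. It shows that, after a deterministic change of the spectral variable, the top corner of the associated Jacobi matrix is close in total variation to that of the Gaussian ensemble.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the law of the extreme eigenvalues for a class of strongly interacting random matrices. For $\beta=1,2,4$ let $\HH$ be the space of self-adjoint $n\times n$ matrices with real, complex or quaternion entries. Write $\tr$ for the real part of the trace, $|X|=(\tr X^2)^{1/2}$ for the Euclidean norm, and $\|X\|$ for the operator norm. A multi-matrix model is a random $d$-tuple in $\HH^d$ with density
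\begin{equation}\label{e:model}
\frac1Z\exp\big(-n\beta\tr V(X_1,\dots,X_d)\big),
\end{equation}
where $V$ is a noncommutative polynomial, with real coefficients unless $\beta=2$. We assume that $\Hess\tr V\ge c_->0$ on $\HH^d$ for all $n$. By Davis's theorem \cite{Davis}, an example is
\begin{equation}\label{e:example}
V=\sum_iV_i(X_i)+t\sum_{i<j}(X_i-X_j)^4,\qquad V_i''\ge c_-,\quad t\ge0 .
\end{equation}

For $d=1$ the eigenvalues form a log-gas. Edge universality has then been proved by orthogonal polynomials \cite{DG}, by tridiagonal models \cite{KRV}, by Dyson Brownian motion \cite{BEY}, by transport \cite{BFG} and by loop equations \cite{BH}.

For $d\ge2$ there is in general no tractable formula for the eigenvalue density. Convexity is the standard hypothesis of the macroscopic theory \cite{GMS,GS,Jekel}, but results at the edge have required more. One route is integrability. Duits, Kuijlaars and Mo \cite{DKM} treat two Hermitian matrices with interaction $\tr X_1X_2$ and even potentials, one of them quartic. The other route is perturbation theory. Figalli and Guionnet \cite{FG}, in the work closest to ours, prove universality for general polynomial interactions multiplied by a sufficiently small constant. To our knowledge the general convex case, even \eqref{e:example} with large $t$, has remained open.

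The limit is described by the Stochastic Airy Operator of Ram\'irez, Rider and Vir\'ag \cite{RRV},
\[
\SAO=-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}W'(x),
\]
on $\R_+$ with a Dirichlet condition at $0$. Here $W$ is a Brownian motion. Let $\Lambda_1<\Lambda_2<\cdots$ be its eigenvalues, so that $-\Lambda_1$ has the Tracy--Widom-$\beta$ law. Eigenvalues of matrices are listed in decreasing order, $\lambda_1\ge\lambda_2\ge\cdots$.

\begin{theorem}\label{t:main}
For the model \eqref{e:model} there are deterministic $\mathcal E_{n,i}$ and $\gamma_{n,i}$, the latter bounded away from $0$ and $\infty$, such that for every $k$ the vectors
\[
\xi_{n,i}=\Big(\gamma_{n,i}\,n^{2/3}\big(\mathcal E_{n,i}-\lambda_j(X_i)\big)\Big)_{j\le k},\qquad i=1,\dots,d,
\]
converge jointly in law to $d$ independent copies of $(\Lambda_1,\dots,\Lambda_k)$.
\end{theorem}

The algebraic form of the potential plays no role. Call a function on $\HH^d$ \emph{invariant} if it is unchanged when all matrices are conjugated by the same orthogonal, unitary or symplectic matrix, according to $\beta$. Let $\BB_R=\{\max_i\|X_i\|\le R\}$.

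\begin{theorem}\label{t:general}
Fix $0<c_-\le c_+$ and $0<R_0<R_1$. Let $U_n$ be invariant $C^2$ functions on $\BB_{R_1}$ with $c_-\le\Hess U_n\le c_+$. Suppose that the law of $(X_1,\dots,X_d)$ gives $\BB_{R_0}$ probability tending to one, and that on $\BB_{R_1}$ it has density proportional to $e^{-n\beta U_n}$. Then the conclusion of Theorem \ref{t:main} holds. Moreover, for each $i$ and each bounded continuous $f$,
\begin{equation}\label{e:quenched}
\E\big[f(\xi_{n,i})\mid X_l,\ l\ne i\big]\to\E f(\Lambda_1,\dots,\Lambda_k)\qquad\text{in }L^1 .
\end{equation}
\end{theorem}

Thus $U_n$ may contain products of traces, the model may have a cutoff, and nothing is assumed about third derivatives. The constants are specified in Remark \ref{r:constants}. They have the expected limits whenever the model has a limiting spectral distribution; see \cite{GS,Jekel} for sufficient conditions.

\begin{proposition}\label{p:limit}
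In Theorem \ref{t:general}, suppose that the empirical eigenvalue distribution of $X_i$ converges in probability to a deterministic probability measure $\mu$. Then the support of $\mu$ is an interval, $\mathcal E_{n,i}$ converges to its right endpoint $\mathcal E$, and $\gamma_{n,i}$ converges to some $\gamma>0$. The measure $\mu$ has a density, asymptotic to $\pi^{-1}\gamma^{3/2}\sqrt{\mathcal E-x}$ as $x\uparrow\mathcal E$.
\end{proposition}

We do not prove that $\mathcal E_{n,i}-\mathcal E=o(n^{-2/3})$, so the centering in Theorem \ref{t:main} depends on $n$.

\subsection{Methods of the proof}

The main idea comes from Krishnapur, Rider and Vir\'ag \cite{KRV}. They replace an invariant ensemble by the Jacobi matrix of its spectral measure and use convexity in the entries of that matrix. A convexity constant of order $n$ controls each coordinate to precision $n^{-1/2}$. This is too coarse for an edge eigenvalue, but it is the true size of the fluctuations of a Jacobi entry. The edge is read from roughly the first $n^{1/3}$ entries, whose law can therefore be approximated in total variation.

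In \cite{KRV} the Jacobi entries also have an interaction of finite range. That is lost once $X_2,\dots,X_d$ are integrated out. What remains is an unknown invariant potential for $X_1$ with two-sided Hessian bounds (Section \ref{s:reduction}). In place of finite range we use the following observation. Suppose the law of a Jacobi matrix has density $e^L$ with respect to the Gaussian model, where $L$ is a function of the eigenvalues. Let $\psi_j$ be the normalized eigenvectors. Then the squared gradient of $L$ in the first $m$ rows is at most
\begin{equation}\label{e:idea}
4\sum_j(\partial_jL)^2\omega_j,\qquad \omega_j=\sum_{k\le m}\psi_j(k)^2 .
\end{equation}
If this is $o(n)$, convexity forces those rows to have almost the Gaussian law. Most of the $\omega_j$ are small, so rough bounds on $\nabla L$ suffice.

Section \ref{s:tridiagonal} reduces the theorem to such a statement about the top corner. Section \ref{s:eigenvalues} gives rough bounds on the eigenvalues. Section \ref{s:effective} constructs a change of variable $\zeta$, and Section \ref{s:force} bounds $\nabla L$ for the matrix $\zeta^{-1}(X_1)$. We estimate \eqref{e:idea} in Section \ref{s:corner} and finish in Section \ref{s:together}.

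Several other ingredients are borrowed. Changing variables by the map between equilibrium measures is due to Shcherbina \cite{Sh} and to Bekerman, Figalli and Guionnet \cite{BFG}. Comparing local statistics through entropy and Dirichlet forms goes back to Erd\H os, Schlein and Yau \cite{ESY}. Our rough bounds come from Caffarelli's contraction theorem \cite{Caf}.

\medskip\noindent\emph{Notation.}
Constants $c,C>0$ do not depend on $n$, which is always large. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for bounds in both directions. An event is \emph{overwhelming} if its complement has probability $O(n^{-p})$ for every $p$. We write $A\prec B$ if $\{|A|\le n^\delta B\}$ is overwhelming for every $\delta>0$, uniformly in any indices. If $A\prec n^s$ and $\E A^2\le n^C$, then $\E|A|\prec n^s$ by Cauchy--Schwarz. For vectors, $|v|$ is the Euclidean norm and $|v|_\infty$ the maximum norm. Throughout,
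\[
\eps=n^{-4/7},\qquad m=\lfloor n^{1/3+1/100}\rfloor .
\]

\section{Reduction to one matrix}\label{s:reduction}

Let $\CC(c_-,c_+)$ be the class of functions $U$ on a Euclidean space such that $U-c_-|x|^2/2$ is convex and $U-c_+|x|^2/2$ is concave. Their gradients are $c_+$-Lipschitz. Call a probability measure \emph{$\theta$-convex} if it has density $e^{-A}$ on an open convex set, with $A-\theta|x|^2/2$ convex. We write $\Ent$ for relative entropy, $W_2$ for the quadratic Wasserstein distance, and $\NN$ for the standard normal distribution function.

\begin{fact}[\cite{BaL,BoL}]
Let $\mu$ be $\theta$-convex. If $\nu=e^L\mu$ is a probability measure with $L$ locally Lipschitz, then
\begin{equation}\label{e:LSI}
\frac\theta2W_2(\nu,\mu)^2\le\Ent(\nu|\mu)\le\frac1{2\theta}\int|\nabla L|^2\,d\nu .
\end{equation}
The Poincar\'e inequality $\Var_\mu f\le\theta^{-1}\int|\nabla f|^2d\mu$ holds. The $t$-neighborhood $B^t$ of a Borel set $B$ satisfies
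\begin{equation}\label{e:iso}
\NN^{-1}(\mu(B^t))\ge\NN^{-1}(\mu(B))+t\sqrt\theta .
\end{equation}
\end{fact}

The next lemma is standard, compare \cite{GMS}.

\begin{lemma}[Bounded norms]\label{l:norm}
The model \eqref{e:model} satisfies the hypotheses of Theorem \ref{t:general}.
\end{lemma}

\begin{proof}
Put $U=\tr V$. Since $|\tr(AHBH')|\le\|A\|\|B\||H||H'|$, the Hessian of $U$ is bounded on each $\BB_R$ uniformly in $n$. It remains to find $R_0$.

Integration by parts gives $\E\langle\nabla U(X),X\rangle=\dim(\HH^d)/(n\beta)\lesssim n$. Also
\[
\langle\nabla U(X),X\rangle\ge c_-|X|^2-|\nabla U(0)||X|,\qquad|\nabla U(0)|\lesssim\sqrt n .
\]
Hence $\E|X|^2\lesssim n$. By invariance $\E X_i$ is a scalar matrix, so $\|\E X_i\|\lesssim1$.

For a unit vector $u$, Gaussian concentration, a consequence of \eqref{e:iso}, gives $\P(|u^*(X_i-\E X_i)u|>t)\le Ce^{-cnt^2}$. A union bound over a $1/4$-net of the sphere, of size at most $9^{\beta n}$, finishes the proof.
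\end{proof}

\begin{lemma}[Global Hessian bounds]\label{l:extension}
The law in Theorem \ref{t:general} is within $o(1)$ in total variation of a law with density proportional to $e^{-n\beta U}$ on all of $\HH^d$. Here $U$ is smooth, invariant, and in $\CC(c,C)$.
\end{lemma}

\begin{proof}
Let $U^0=U_n-c_-|X|^2/4$ and $M=2c_+^2/c_-$. For $X,Y$ in the convex set $\BB_{R_1}$,
\[
U^0(Y)-U^0(X)-\langle\nabla U^0(X),Y-X\rangle\ge\frac{c_-}4|X-Y|^2\ge\frac{|\nabla U^0(X)-\nabla U^0(Y)|^2}{2M}.
\]
By \cite{ALM}, the inequality between the outer terms implies that $U^0$ has a convex extension to the whole space with $M$-Lipschitz gradient. Average this extension over conjugations and add $c_-|X|^2/4$. The result is an invariant extension of $U_n$ in $\CC(c,C)$.

Let $\mu$ be the corresponding law. Conditioned on $\BB_{R_1}$, it agrees with the original law conditioned on that set. In particular $\mu(\BB_{R_0})/\mu(\BB_{R_1})\to1$. Write $\mu(\BB_{R_1})=\NN(u_n)$. If $u_n\le u<\infty$ along a subsequence, then \eqref{e:iso} and the log-concavity of $\NN$ give
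\[
\frac{\mu(\BB_{R_0})}{\mu(\BB_{R_1})}\le\frac{\NN(u_n-c\sqrt n)}{\NN(u_n)}\le\frac{\NN(u-c\sqrt n)}{\NN(u)}\to0,
\]
a contradiction. So $\mu(\BB_{R_1})\to1$, and the two laws are close.

Finally, convolve the potential with a smooth radial probability kernel of radius $1/n$. This preserves invariance and the class $\CC(c,C)$. It changes the potential by $O(n^{-2})$, uniformly.
\end{proof}

From now on we work with this $U$ and rename its constants $c_\pm$. We concentrate on $X_1$.

\begin{lemma}[Marginals]\label{l:marginal}
The density of $X_1$ is proportional to $e^{-n\beta F}$, with $F$ smooth, invariant and in $\CC(c_-,c_+)$. If $G$ is a measurable function of $X_2,\dots,X_d$ with values in $[1,2]$, there is an invariant $C^2$ function $D$ with
\begin{equation}\label{e:D}
0\le D\le\log2,\qquad|\nabla D|\lesssim\sqrt n,\qquad\|\Hess D\|\lesssim n,
\end{equation}
such that $\E[Gf(X_1)]=\E[e^{D(X_1)}f(X_1)]$ for all bounded invariant $f$. The constants do not depend on $G$.
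\end{lemma}

\begin{proof}
Pr\'ekopa's theorem shows that $F-c_-|X|^2/2$ is convex. H\"older's inequality shows that $F-c_+|X|^2/2$ is concave.

Fix $X,H\in\HH$ with $|H|=1$. Let $p_t$ and $\E_t$ be the conditional density and expectation given $X_1=X+tH$. With dots for derivatives in $t$,
\[
\frac{\dot p_t}{p_t}=s:=-n\beta(\dot U-\E_t\dot U),\qquad
\frac{\ddot p_t}{p_t}=s^2-\E_ts^2-n\beta(\ddot U-\E_t\ddot U).
\]
The function $\dot U$ is $c_+$-Lipschitz and the conditional law is $n\beta c_-$-convex. So $\E_ts^2\lesssim n$ by the Poincar\'e inequality. Since $|\ddot U|\le c_+$, the function $\E[G\mid X_1=X]$ has gradient $O(\sqrt n)$ and Hessian $O(n)$. Its values lie in $[1,2]$. Take $e^D$ to be its average over conjugations.
\end{proof}

\section{Tridiagonal models and a criterion}\label{s:tridiagonal}

Let $Y$ be a random matrix with an invariant density and eigenvalues $y_j$. Its spectral measure at the first coordinate vector is $\sum_jp_j\delta_{y_j}$. The weights are Dirichlet$(\beta/2,\dots,\beta/2)$ and independent of $y$. The \emph{Jacobi matrix} of $Y$ is the unique symmetric tridiagonal matrix $T$, with diagonal entries $a_k$ and off-diagonal entries $b_k>0$, that has the same spectral measure. Its principal submatrix on the indices $k,\dots,l$ is denoted $T[k,l]$.

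The Gaussian ensemble has density proportional to $e^{-n\beta|Y|^2/4}$. Let $z_1>\dots>z_n$ be its eigenvalues and $Q$ the law of its Jacobi matrix. Let $\sigma$ be the semicircle law on $[-2,2]$. Define $q_0,\dots,q_n\in[-2,2]$ and $s_1,\dots,s_n$ by
\[
\sigma([q_j,2])=j/n,\qquad s_j=n^{-2/3}\min(j,n+1-j)^{-1/3},
\]
and put $q=(q_1,\dots,q_n)$. The square-root decay of $\sigma$ gives
\begin{equation}\label{e:quantiles}
q_{j-1}-q_j\asymp s_j,\qquad|q_i-q_j|\gtrsim|i-j|^{2/3}\max(s_i,s_j),\qquad\sum_js_j^2\asymp\frac1n .
\end{equation}

\begin{fact}\label{f:gauss}
The Gaussian ensemble has the following properties.
\begin{enumerate}
\item[(i)] \cite{DE} The density of $Q$ is proportional to
\[
\prod_{k=1}^ne^{-n\beta a_k^2/4}\prod_{k=1}^{n-1}b_k^{\beta(n-k)-1}e^{-n\beta b_k^2/2}.
\]
In particular $Q$ is a product of $(n\beta/2)$-convex measures.
\item[(ii)] \cite{RRV} For fixed $k$, $(n^{2/3}(2-z_j))_{j\le k}$ converges in law to $(\Lambda_j)_{j\le k}$.
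\item[(iii)] \cite{LR} For $0<t\le1$, $\P(z_1\ge2+t)\le Ce^{-cnt^{3/2}}$.
\item[(iv)] \cite{BEY} We have $|z_j-q_j|\prec s_j$. Hence $|z-q|\prec n^{-1/2}$.
\end{enumerate}
\end{fact}

For a law $P$ on Jacobi matrices, let $P_m$ be the law of $(a_k,b_k)_{k\le m}$. The rest of the paper verifies the hypotheses of the following criterion.

\begin{proposition}[The corner determines the edge]\label{p:criterion}
Suppose that $\Ent(P|Q)\prec1$ and $\operatorname{dist}_{TV}(P_m,Q_m)\to0$. Then under $P$ the vector $(n^{2/3}(2-\lambda_j(T)))_{j\le k}$ converges in law to $(\Lambda_j)_{j\le k}$.
\end{proposition}

\begin{proof}
Let $l=\lfloor m/2\rfloor$ and let $A$ be the event $\lambda_1(T[l+1,n])>2-l/(2n)$. Under $Q$, this submatrix is $\sqrt{1-l/n}$ times the Gaussian model of size $n-l$. By Fact \ref{f:gauss}(iii), $Q(A)\le C\exp(-cn^{3/200})$. The entropy inequality gives
\[
P(A)\le\frac{\Ent(P|Q)+\log2}{\log(1/Q(A))}\to0 .
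\]
Also $\max_{k\le m}b_k\le2$ with probability tending to one, under $Q$ and hence under $P$. Work on this event, outside $A$.

Let $t_k$ equal $0$ for $k\le l$ and $\pi/2$ for $k\ge m$, and be linear in between. For $f\in\R^n$ put $f'_k=f_k\cos t_k$ and $f''_k=f_k\sin t_k$. The map $f\mapsto(f',f'')$ is an isometry, and
\[
\langle f,Tf\rangle-\langle f',Tf'\rangle-\langle f'',Tf''\rangle
=2\sum_kb_kf_kf_{k+1}\big(1-\cos(t_{k+1}-t_k)\big)\le\frac{C|f|^2}{m^2}.
\]
Compare $T$ with $T[1,m]\oplus T[l+1,n]$ by the min-max principle. Together with interlacing, this gives
\[
\lambda_j(T[1,m])\le\lambda_j(T)\le\max\Big(\lambda_j(T[1,m]),\,2-\frac l{2n}\Big)+\frac C{m^2}.
\]
Here $n^{2/3}l/n\to\infty$ and $n^{2/3}/m^2\to0$. Under $Q$, Fact \ref{f:gauss}(ii) now shows that the scaled top eigenvalues of $T[1,m]$ converge to $(\Lambda_j)_{j\le k}$. By the total variation hypothesis they do so under $P$. The same display carries this over to $T$.
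\end{proof}

\section{Bounding the eigenvalues}\label{s:eigenvalues}

An invariant function on $\HH$ restricts, on diagonal matrices, to a symmetric function on $\R^n$. We use the same letter for both.

\begin{lemma}[Invariant gradients]\label{l:symmetric}
Let $\varphi$ be invariant and $C^1$. If $X$ has eigenvalues $x_j$, then $\nabla\varphi(X)$ has eigenvalues $\partial_j\varphi(x)$. If $\nabla\varphi$ is $M$-Lipschitz, then
\[
|\partial_i\varphi(x)-\partial_j\varphi(x)|\le M|x_i-x_j| .
\]
If $\varphi\in\CC(c,C)$ and $x_i\ne x_j$, then $(\partial_i\varphi(x)-\partial_j\varphi(x))/(x_i-x_j)\in[c,C]$.
\end{lemma}

\begin{proof}
The gradient commutes with conjugation. At $\diag(x)$ it is therefore fixed by all diagonal sign matrices, so it is diagonal. This proves the first claim. Let $x'$ be $x$ with entries $i$ and $j$ exchanged. Then
\[
x-x'=(x_i-x_j)(e_i-e_j),\qquad\nabla\varphi(x)-\nabla\varphi(x')=(\partial_i\varphi(x)-\partial_j\varphi(x))(e_i-e_j),
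\]
and the other claims follow.
\end{proof}

We use Caffarelli's theorem \cite{Caf} in the following form, see \cite{CP}. Let $e^{-A}$ and $e^{-B}$ be smooth probability densities on a Euclidean space, with $\Hess A\le\theta_1$ and $\Hess B\ge\theta_2>0$. Then the Brenier map from the first to the second is $\sqrt{\theta_1/\theta_2}$-Lipschitz.

\begin{proposition}[Coupling]\label{p:coupling}
The eigenvalues $\lambda$ of $X_1$ can be coupled with $z$ so that
\begin{equation}\label{e:coupling}
\lambda_i-\lambda_j\asymp z_i-z_j\quad(i<j),\qquad|\lambda-\lambda^*|\lesssim|z-q|,
\end{equation}
for a deterministic vector $\lambda^*_1>\dots>\lambda^*_n$.
\end{proposition}

\begin{proof}
Let $\nabla\varphi$ be the Brenier map from the Gaussian ensemble to the law of $X_1$. Its inverse is the Brenier map in the other direction. By Caffarelli's theorem both are Lipschitz, and $\varphi\in\CC((2c_+)^{-1/2},(2c_-)^{-1/2})$. By uniqueness of the map, $\varphi$ is invariant. Now view $\varphi$ as a function on $\R^n$, set $\lambda=\nabla\varphi(z)$ and $\lambda^*=\nabla\varphi(q)$, and apply Lemma \ref{l:symmetric}.
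\end{proof}

An $\ell^2$ bound of order $n^{-1/2}$ could in principle be carried by one coordinate. The next lemma rules this out for the vectors we meet.

\begin{lemma}[Interpolation]\label{l:interpolation}
Let $v$ be a random vector with $|v|\prec n^{-1/2}$ and $|v_i-v_j|\lesssim|z_i-z_j|+|q_i-q_j|$. Then $|v|_\infty\prec\eps$.
\end{lemma}

\begin{proof}
Given $j$, there are at least $cn\eps^{3/2}=cn^{1/7}$ indices $i$ with $|q_i-q_j|\le\eps$. One of them has $|v_i|\lesssim n^{-1/14}|v|\prec\eps$. For all of them $|v_i-v_j|\prec\eps$, by Fact \ref{f:gauss}(iv).
\end{proof}

\section{An effective potential}\label{s:effective}

We next replace the force $\nabla F$ by a one-body force. Let $g_*$ be the piecewise linear function with $g_*(\lambda^*_j)=\partial_jF(\lambda^*)$, continued with slope $c_-$ outside $[\lambda_n^*,\lambda_1^*]$. By Lemma \ref{l:symmetric} its slopes lie in $[c_-,c_+]$. Put
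\[
v_j=\partial_jF(\lambda)-g_*(\lambda_j).
\]
Then $|v|\le2c_+|\lambda-\lambda^*|$ and $|v_i-v_j|\le2c_+|\lambda_i-\lambda_j|$. By \eqref{e:coupling} and Lemma \ref{l:interpolation},
\begin{equation}\label{e:v}
|v|\lesssim|z-q|\prec n^{-1/2},\qquad|v|_\infty\prec\eps .
\end{equation}

\subsection{Local minimizers and smoothing}

Let $\alpha(dx)=dx/(\pi\sqrt{4-x^2})$ on $[-2,2]$. Every interval $J$ has $\alpha(J)\lesssim|J|^{1/2}$. For a function $g$ with slopes in $[c_-,c_+]$ and primitive $V_g$, consider
\begin{equation}\label{e:local}
\int V_g(a+bx)\,\alpha(dx)-\log b,\qquad a\in\R,\ b>0 .
\end{equation}
This is the function that defines the local minimizers at the top of the matrix in \cite{KRV}. It is strongly convex with constant $c_-$. Its minimizer is characterized by
\[
\int g(a+bx)\,\alpha(dx)=0,\qquad b\int x\,g(a+bx)\,\alpha(dx)=1 .
\]
Since $\alpha$ has mean $0$ and variance $2$, the second equation gives $2c_-b^2\le1\le2c_+b^2$.

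Let $(a_*,b_*)$ be the minimizer for $g_*$. On the two intervals of radius $3\eps$ about $a_*\pm2b_*$, replace $g_*$ by its chord. Then convolve with a smooth symmetric probability kernel of radius $1/n$. Call the result $g$, and its minimizer $(a^\dagger,b^\dagger)$.

The difference $g-g_*$ is $O(\eps)$ within $4\eps$ of $a_*\pm2b_*$, and $O(1/n)$ elsewhere. So the gradient of \eqref{e:local} at $(a_*,b_*)$ is $O(\eps^{3/2})$. By strong convexity $|a^\dagger-a_*|+|b^\dagger-b_*|\lesssim\eps^{3/2}$. In particular $g$ is affine within distance $\eps$ of $a^\dagger\pm2b^\dagger$.

Now replace $X_1$ by $(X_1-a^\dagger)/b^\dagger$ and $g$ by $b^\dagger g(a^\dagger+b^\dagger\,\cdot)$, and transform $F,D,g_*,\lambda^*$ accordingly. Since $b^\dagger\asymp1$, all earlier bounds persist with new constants. We keep this normalization until Section \ref{s:together}. With
\[
\kappa(x)=\big||x|-2\big|,\qquad w(x)=\sqrt{\kappa(x)+\eps},
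\]
we have
\begin{equation}\label{e:g}
\begin{gathered}
g'\asymp1,\qquad|g''|\lesssim n,\qquad g''=0\ \text{ on }\{\kappa\le c\eps\},\\
|g-g_*|\lesssim n^{-1}+\eps\one_{\kappa\le C\eps},\qquad\int g\,d\alpha=0,\qquad\int xg\,d\alpha=1 .
\end{gathered}
\end{equation}

\subsection{The change of variable}

Write $g[x,t]=(g(x)-g(t))/(x-t)$, and let $\mathsf H\mu(x)=\mathrm{p.v.}\int\mu(dt)/(x-t)$. Define
\[
h(x)=2\int g[x,t]\,\alpha(dt),\qquad\rho=h\sigma,\qquad S(x)=\tfrac12\operatorname{sgn}(x)\sqrt{(x^2-4)_+}\,.
\]
This is the classical formula for the equilibrium measure: $\rho$ is a probability measure, and on all of $\R$
\begin{equation}\label{e:equilibrium}
g-\mathsf H\rho=hS,\qquad x/2-\mathsf H\sigma(x)=S(x).
\end{equation}
To check it, first let $g$ be a polynomial with the two moments in \eqref{e:g}. Then
\[
g(u)-\tfrac12h(u)\sqrt{u^2-4}=\sqrt{u^2-4}\int\frac{g(t)}{u-t}\,\alpha(dt)
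\]
is analytic off $[-2,2]$ and asymptotic to $1/u$. Its jump identifies it as $\int\rho(dt)/(u-t)$. Approximation in $C^2$ on compact intervals gives the general case.

\begin{lemma}[The density]\label{l:h}
We have $h\asymp1$, $|h(x)-h(x')|\lesssim|x-x'|^{1/2}$ and $|h'|\lesssim(\log n)/w$.
\end{lemma}

\begin{proof}
The first claim follows from $g'\asymp1$. A dyadic decomposition and the bound $\alpha(J)\lesssim|J|^{1/2}$ give
\begin{equation}\label{e:dyadic}
\int_{|x-t|>u}\frac{\alpha(dt)}{|x-t|}\lesssim u^{-1/2}.
\end{equation}
The second claim follows, since $|g[x,t]-g[x',t]|\lesssim\min(1,|x-x'|/|x-t|)$.

For the third, use $|\partial_xg[x,t]|\lesssim\min(n,|x-t|^{-1})$. Suppose $\kappa=\kappa(x)\ge c\eps/2$. On $|x-t|\le\kappa/2$ the density of $\alpha$ is $O(\kappa^{-1/2})$, so this region contributes $O(\kappa^{-1/2}\log n)$. The rest is covered by \eqref{e:dyadic}. If $\kappa<c\eps/2$, then $\partial_xg[x,t]=0$ for $|x-t|\le c\eps/2$, and \eqref{e:dyadic} applies again.
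\end{proof}

Let $\zeta$ be the increasing map of $[-2,2]$ that carries $\sigma$ to $\rho$. Extend it to $\R$ by its tangent lines at $\pm2$, which exist by the next lemma.

\begin{lemma}[The map]\label{l:zeta}
The map $\zeta$ is $C^1$, and $C^2$ away from $\pm2$. It satisfies
\[
\zeta'\asymp1,\qquad|\zeta''|\lesssim(\log n)/w,\qquad\zeta'(\pm2)=h(\pm2)^{-2/3}.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to work on $[-1,2]$. Since $\rho$ has bounded density, $\zeta(-1)\ge-2+\eta$ for a constant $\eta\in(0,1)$. For $0\le t\le4-\eta$ put
\[
B(t)=\rho([2-t,2])^{2/3}=tM(t)^{2/3},\qquad M(t)=\frac1{2\pi}\int_0^1h(2-tu)\sqrt{u(4-tu)}\,du .
\]
Here $w(2-tu)^2\gtrsim u(t+\eps)$. So Lemma \ref{l:h} gives $M\asymp1$ and $|M'|\lesssim(t+\eps)^{-1/2}\log n$. Differentiating the first expression for $B$,
\[
B'(t)=\frac{h(2-t)\sqrt{4-t}}{3\pi M(t)^{1/3}} .
\]
Hence $B'\asymp1$ and $|B''|\lesssim(t+\eps)^{-1/2}\log n$. Let $B_0$ be the same function for $h=1$. Then $2-\zeta(2-t)=B^{-1}(B_0(t))$, which gives the two bounds. Finally $\zeta'(2)=B_0'(0)/B'(0)=h(2)^{-2/3}$.
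\end{proof}

\begin{remark}[The constants]\label{r:constants}
In the original units, $\mathcal E_{n,1}=a^\dagger+2b^\dagger$ and $\gamma_{n,1}=h(2)^{2/3}/b^\dagger$. They depend on $F$ but not on $D$.
\end{remark}

The effect of $\zeta$ on the repulsion between eigenvalues is measured by
\[
K(x,t)=\partial_x\log\zeta[x,t]=\frac{\zeta'(x)}{\zeta(x)-\zeta(t)}-\frac1{x-t},\qquad K(x,x)=\frac{\zeta''(x)}{2\zeta'(x)} .
\]
Put $w(x,t)=w(x)+|x-t|^{1/2}$, and note that $w(x,t)\ge w(t)$.

\begin{lemma}[The kernel]\label{l:kernel}
We have
\begin{equation}\label{e:K}
|K(x,t)|\lesssim\frac{\log n}{w(x,t)},\qquad|\partial_tK(x,t)|\lesssim\frac{\log n}{w(x,t)\,|x-t|}.
\end{equation}
The function $e(x)=\zeta'(x)g(\zeta(x))-x/2-\int K(x,t)\,\sigma(dt)$ satisfies
\begin{equation}\label{e:e}
|e(x)|\lesssim(|x|-2)_+\log n .
\end{equation}
\end{lemma}

\begin{proof}
The integral of $1/w$ between $x$ and $t$ is always $O(|x-t|^{1/2})$. It is $O(|x-t|/w(x))$ when $|x-t|\le w(x)^2/2$. So the oscillation of $\zeta'$ on this interval is $O(|x-t|\log n/w(x,t))$. Now \eqref{e:K} follows from
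\[
K=\frac{\zeta'(x)-\zeta[x,t]}{\zeta[x,t]\,(x-t)},\qquad\partial_tK=\frac{\zeta'(x)\zeta'(t)-\zeta[x,t]^2}{\zeta[x,t]^2(x-t)^2}.
\]

Next, $\int K(x,t)\sigma(dt)=\zeta'(x)\mathsf H\rho(\zeta(x))-\mathsf H\sigma(x)$. By \eqref{e:equilibrium},
\[
e(x)=\zeta'(x)h(\zeta(x))S(\zeta(x))-S(x).
\]
This vanishes on $[-2,2]$, and is $O(|x|)$ for $|x|\ge3$. For $x=2+u$ with $0<u\le1$, Lemma \ref{l:h} gives $e(x)=\sqrt u\,(\zeta'(2)^{3/2}h(2)-1)+O(u)$. The first term is zero by Lemma \ref{l:zeta}. The left edge is the same.
\end{proof}

\section{Bounding the force}\label{s:force}

Let $V_*$ be a primitive of $g_*$. Let $\mu_*$ be the law on $\{x_1>\dots>x_n\}$ with density proportional to
\[
e^{-n\beta\sum_jV_*(x_j)}\prod_{i<j}(x_i-x_j)^\beta .
\]
It is $cn$-convex. Apply $\zeta^{-1}$ to each coordinate. The resulting law has density proportional to $e^{L_*}$ with respect to the law of $z$, where
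\[
L_*(y)=-n\beta\sum_j\Big(V_*(\zeta(y_j))-\frac{y_j^2}4\Big)+\beta\sum_{i<j}\log\zeta[y_i,y_j]+\sum_j\log\zeta'(y_j).
\]
Call a random vector $y$ \emph{regular} if $|y-q|\prec n^{-1/2}$ and $y_i-y_j\asymp z_i-z_j$ for all $i<j$. The vectors below have densities, so we ignore the event that a coordinate equals $\pm2$.

\begin{proposition}[Force at regular points]\label{p:force}
If $y$ is regular, then $|\nabla L_*(y)|\prec n^{1/2}$ and $|\nabla L_*(y)|_\infty\prec n\eps$.
\end{proposition}

\begin{proof}
Let $I_i=[q_i,q_{i-1}]$. By the definition of $e$,
\begin{align}
\beta^{-1}\partial_jL_*(y)={}&n\zeta'(y_j)(g-g_*)(\zeta(y_j))-ne(y_j)+\Big(\frac1\beta-\frac12\Big)\frac{\zeta''(y_j)}{\zeta'(y_j)}\notag\\
&+\sum_in\int_{I_i}\big(K(y_j,y_i)-K(y_j,t)\big)\,\sigma(dt).\label{e:force}
\end{align}
Put $u_i=|y_i-q_i|+s_i$. By regularity, \eqref{e:quantiles} and Lemma \ref{l:interpolation},
\begin{equation}\label{e:u}
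|u|\prec n^{-1/2},\qquad|u|_\infty\prec\eps .
\end{equation}
Since $w\ge\sqrt\eps$, moving an argument of $w(\cdot)$ or $w(\cdot,\cdot)$ by an amount $\prec\eps$ changes its value, up or down, by a factor $\prec1$. In particular
\begin{equation}\label{e:ws}
1/w(y_j)\prec1/w(q_j)\lesssim ns_j .
\end{equation}

\emph{The first three terms.} By \eqref{e:g} and \eqref{e:e}, the first two terms of \eqref{e:force} are $O(1)$ unless $|y_j|\ge2-C\eps$. By \eqref{e:u} there are $\prec n\eps^{3/2}$ such indices, and for each of them the terms are $\prec n\eps$. The sum of their squares is therefore $\prec n+n^3\eps^{7/2}=2n$. The third term is $\prec ns_j$ by \eqref{e:ws}, and this vector obeys both claimed bounds.

\emph{The sum.} Write $w_{ij}=w(y_j,y_i)$. For $t\in I_i$ we have $|t-y_i|\lesssim u_i$. Use the second bound in \eqref{e:K} if $|t-y_i|\le|y_i-y_j|/2$, and the first otherwise. This gives
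\begin{equation}\label{e:difference}
|K(y_j,y_i)-K(y_j,t)|\prec\frac1{w_{ij}}\min\Big(1,\frac{u_i}{|y_i-y_j|}\Big)\le\frac{2u_i}{w_{ij}\,(|y_i-y_j|+s_i)} .
\end{equation}
We claim that
\begin{equation}\label{e:count}
\frac{1+|i-j|}n\prec w_{ij}\,(|y_i-y_j|+s_i).
\end{equation}
Fix $\delta>0$. If $|i-j|\le n^\delta$, then \eqref{e:count} holds up to a factor $n^\delta$, by \eqref{e:ws} and $w_{ij}\ge w(y_i)$. If $|i-j|>n^\delta$, then \eqref{e:quantiles} and Fact \ref{f:gauss}(iv) give $|z_i-z_j|\asymp|q_i-q_j|$ on an overwhelming event. The same then holds for $|y_i-y_j|$. The density of $\sigma$ between $q_i$ and $q_j$ is $O(w(q_j,q_i))$, so
\[
|i-j|/n\lesssim w(q_j,q_i)|q_i-q_j|\prec w_{ij}|y_i-y_j| .
\]
As $\delta$ is arbitrary, \eqref{e:count} follows.

By \eqref{e:difference} and \eqref{e:count}, the sum in \eqref{e:force} is
\[
\prec n\sum_i\frac{u_i}{1+|i-j|}.
\]
The $n\times n$ matrix with entries $(1+|i-j|)^{-1}$ has norm $O(\log n)$ on both $\ell^2$ and $\ell^\infty$. Now \eqref{e:u} finishes the proof.
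\end{proof}

Formula \eqref{e:force} also gives the deterministic bound $|\nabla L_*(y)|\le n^C(1+|y|)$, which lets us pass to expectations.

We have not yet shown that $\rho$ describes the eigenvalues of $X_1$. This follows by comparing both $\lambda$ and $\zeta(z)$ with $\mu_*$.

\begin{proposition}[Consistency]\label{p:consistency}
We have $|\lambda^*-\zeta(q)|\prec n^{-1/2}$, and the vector $y=\zeta^{-1}(\lambda)$ is regular.
\end{proposition}

\begin{proof}
The log density of $\lambda$ with respect to $\mu_*$ has gradient $-n\beta v$. By \eqref{e:LSI} and \eqref{e:v},
\[
W_2(\operatorname{Law}(\lambda),\mu_*)^2\lesssim\E|v|^2\prec1/n .
\]
The log density of $\zeta(z)$ with respect to $\mu_*$ is $-L_*\circ\zeta^{-1}$ plus a constant. The vector $z$ is regular, so \eqref{e:LSI} and Proposition \ref{p:force} give
\[
W_2(\operatorname{Law}(\zeta(z)),\mu_*)^2\lesssim n^{-2}\,\E|\nabla L_*(z)|^2\prec1/n .
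\]
Hence $|\E\lambda-\E\zeta(z)|\prec n^{-1/2}$. Both $|\E\lambda-\lambda^*|$ and $|\E\zeta(z)-\zeta(q)|$ are at most $C\E|z-q|\prec n^{-1/2}$. This proves the first claim. The second follows from \eqref{e:coupling} and $\zeta'\asymp1$.
\end{proof}

\section{Gaussian approximation of the top corner}\label{s:corner}

Let $D$ be invariant and satisfy \eqref{e:D}. Reweight the probability space by $e^{D(\lambda)}/\E e^{D(\lambda)}$. This factor lies in $[1/2,2]$, so all bounds stated with $\prec$ remain true. The density of $X_1$ is still invariant.

Let $T$ be the Jacobi matrix of $\zeta^{-1}(X_1)$, and let $P$ be its law. Its eigenvalues are $y=\zeta^{-1}(\lambda)$. Under both $P$ and $Q$ the spectral weights are Dirichlet and independent of the eigenvalues. So $dP/dQ$ is proportional to $e^{L(y)}$, where
\[
L(y)=L_*(y)-n\beta\Big(F(\zeta(y))-\sum_jV_*(\zeta(y_j))\Big)+D(\zeta(y)).
\]
Its gradient $r=\nabla L(y)$ has entries
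\[
r_j=\partial_jL_*(y)+\zeta'(y_j)\big(\partial_jD(\lambda)-n\beta v_j\big).
\]
By \eqref{e:D} and Lemma \ref{l:symmetric}, Lemma \ref{l:interpolation} applies to $\nabla D(\lambda)/n$. Combining this with \eqref{e:v} and Propositions \ref{p:force} and \ref{p:consistency},
\begin{equation}\label{e:r}
|r|^2\prec n,\qquad|r|_\infty^2\prec n^{6/7}.
\end{equation}
We also have the deterministic bound $|r|\le n^C(1+|z|)$.

Let $\psi_j$ be the normalized eigenvectors of $T$, and let $\omega_j\le1$ be as in \eqref{e:idea}. Put $j_0=\lceil n^{1/8}\rceil$.

\begin{lemma}[Most eigenvectors avoid the corner]\label{l:deloc}
For $j_0\le j\le n+1-j_0$ we have $\omega_j\prec n^{-1/50}$.
\end{lemma}

\begin{proof}
Let $\pi_k$ be the orthonormal polynomials of $\sum_ip_i\delta_{y_i}$, so that $\psi_j(k)^2=p_j\pi_{k-1}(y_j)^2$. Put $\Pi(x)=\sum_{k<m}\pi_k(y_j)\pi_k(x)$. Both $\Pi(y_j)$ and $\sum_ip_i\Pi(y_i)^2$ equal $\omega_j/p_j$. Therefore
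\begin{equation}\label{e:christoffel}
\omega_j=\frac{p_j\Pi(y_j)^2}{\sum_ip_i\Pi(y_i)^2}.
\end{equation}
Let $J=[y_{n+1-j_0},y_{j_0}]$ and $M=\max_J|\Pi|$. Markov's inequality for polynomials gives $|\Pi'|\le2m^2M/|J|$ on $J$. So $|\Pi|\ge M/2$ on some interval $J'\subset J$ of length $|J|/(4m^2)$.

By regularity and Fact \ref{f:gauss}(iv), the event $|J|\ge1$ is overwhelming, and all gaps between consecutive eigenvalues in $J$ are $\prec s_{j_0}\le n^{-2/3-1/24}$. Since $1/24-2/100>1/50$, on an overwhelming event $J'$ contains at least $n^{1/50}$ consecutive eigenvalues.

Write the $p_i$ as independent Gamma$(\beta/2)$ variables divided by their sum. Chernoff bounds give $\max_ip_i\prec1/n$. They also show that, on an overwhelming event, every run of at least $n^{1/50}$ consecutive weights has sum at least $n^{1/50}/(4n)$. The numerator of \eqref{e:christoffel} is thus $\prec M^2/n$, and the denominator is at least $cM^2n^{1/50}/n$.
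\end{proof}

\begin{proposition}[Gaussian approximation]\label{p:corner}
We have $\Ent(P|Q)\prec1$ and $\Ent(P_m|Q_m)\prec n^{-1/56}$. In particular $\operatorname{dist}_{TV}(P_m,Q_m)\to0$.
\end{proposition}

\begin{proof}
Let $\Gamma=\sum_jr_j\psi_j\psi_j^{\mathsf T}$. First order perturbation theory gives $\partial_{a_k}L=\Gamma_{kk}$ and $\partial_{b_k}L=2\Gamma_{k,k+1}$. Write $\nabla_m$ for the gradient in $(a_k,b_k)_{k\le m}$. Then
\[
|\nabla_mL|^2\le4\sum_{k\le m}(\Gamma^2)_{kk}=4\sum_jr_j^2\omega_j .
\]
In the same way, the squared gradient in all the entries is at most $4|r|^2$. Since $Q$ is $(n\beta/2)$-convex, \eqref{e:LSI} and \eqref{e:r} give $\Ent(P|Q)\lesssim\E|r|^2/n\prec1$.

For the corner, split off the at most $2j_0$ indices not covered by Lemma \ref{l:deloc}. By \eqref{e:r},
\[
\sum_jr_j^2\omega_j\prec n^{1/8}n^{6/7}+n^{1-1/50}\lesssim n^{1-1/56}.
\]
Condition on the entries with $k>m$. Since $Q$ is a product measure, the conditional law of the remaining entries under $P$ has density proportional to $e^L$ with respect to $Q_m$. Apply \eqref{e:LSI} to this conditional law and average. Relative entropy is convex, so
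\[
\Ent(P_m|Q_m)\le\frac1{n\beta}\,\E|\nabla_mL|^2\prec n^{-1/56}.
\]
The last claim is Pinsker's inequality.
\end{proof}

\section{Putting the pieces together}\label{s:together}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:general}]
By Lemma \ref{l:norm} it suffices to prove Theorem \ref{t:general}. The joint convergence follows from \eqref{e:quenched}, applied to one factor of $\prod_if_i(\xi_{n,i})$ at a time. So we prove \eqref{e:quenched}, and we may take $i=1$.

Put $\bar f=\E f(\Lambda_1,\dots,\Lambda_k)$. The claim is equivalent to
\begin{equation}\label{e:goal}
\E\big[G_n\,(f(\xi_{n,1})-\bar f)\big]\to0
\end{equation}
for every sequence of measurable functions $G_n$ of $X_2,\dots,X_d$ with values in $[1,2]$. Indeed, every function bounded by $1$ in absolute value is a difference of two such functions. Statement \eqref{e:goal} is unaffected by an $o(1)$ change in total variation, so we may use the law from Lemma \ref{l:extension}.

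Let $D$ be the function that Lemma \ref{l:marginal} associates with $G_n$. We must show that $\xi_{n,1}$ converges in law to $(\Lambda_j)_{j\le k}$ under the reweighted measure of Section \ref{s:corner}. By Propositions \ref{p:corner} and \ref{p:criterion}, the vector $(n^{2/3}(2-y_j))_{j\le k}$ has this limit.

In the original units $\lambda_j(X_1)=a^\dagger+b^\dagger\zeta(y_j)$. Lemma \ref{l:zeta} and Remark \ref{r:constants} give
\[
\gamma_{n,1}\big(\mathcal E_{n,1}-\lambda_j(X_1)\big)=\frac{2-\zeta(y_j)}{\zeta'(2)}=2-y_j+O\big(|2-y_j|^{3/2}\log n\big).
\]
After multiplication by $n^{2/3}$ the error tends to zero in probability.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit}]
By Proposition \ref{p:consistency}, the image of $h\sigma$ under $x\mapsto a^\dagger+b^\dagger x$ converges weakly to $\mu$. Since $b^\dagger\asymp1$, the sequence $a^\dagger$ is bounded. By Lemma \ref{l:h} and the Arzel\`a--Ascoli theorem, the triples $(a^\dagger,b^\dagger,h)$ are precompact, with the uniform topology on $[-2,2]$ for $h$.

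Any limit $(a,b,h_\infty)$ has $b>0$ and $h_\infty$ continuous and positive. It represents $\mu$ as the image of $h_\infty\sigma$ under $x\mapsto a+bx$. This determines the triple, so the whole sequence converges. Thus $\mathcal E=a+2b$ and $\gamma=h_\infty(2)^{2/3}/b$. Near $\mathcal E$ the density of $\mu$ is asymptotic to $\pi^{-1}h_\infty(2)b^{-3/2}\sqrt{\mathcal E-x}$, as claimed.
\end{proof}

\section{Extensions and the nonconvex case}

The conclusion of Lemma \ref{l:extension} is stable under a fixed invertible real linear change of $X_1,\dots,X_d$. So both theorems hold for any $d$ linearly independent real linear combinations of the matrices. In particular they apply to $-X_i$, that is, to the bottom edge.

Convexity cannot simply be dropped. Already for $d=1$ there are nonconvex potentials whose edge laws are not Tracy--Widom \cite{CIK}. We have not treated regular edges of nonconvex models, nonlinear polynomials in the $X_i$, or potentials that contain deterministic matrices. For the last two, \cite{FG} has results in the perturbative regime.

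\begin{thebibliography}{99}

\bibitem{ALM} D. Azagra, E. Le Gruyer and C. Mudarra. Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of 1-jets in Hilbert and superreflexive spaces. \emph{J. Funct. Anal.} 274, 2018.

\bibitem{BaL} D. Bakry and M. Ledoux. L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Invent. Math.} 123, 1996.

\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.} 338, 2015.

\bibitem{BoL} S. Bobkov and M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10, 2000.

\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332, 2014.

\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617, 2026.

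\bibitem{Caf} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.

\bibitem{CP} S. Chewi and A.-A. Pooladian. An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. \emph{C. R. Math.} 361, 2023.

\bibitem{CIK} T. Claeys, A. Its and I. Krasovsky. Higher-order analogues of the Tracy--Widom distribution and the Painlev\'e II hierarchy. \emph{Comm. Pure Appl. Math.} 63, 2010.

\bibitem{Davis} C. Davis. All convex invariant functions of Hermitian matrices. \emph{Arch. Math.} 8, 1957.

\bibitem{DG} P. Deift and D. Gioev. Universality at the edge of the spectrum for unitary, orthogonal, and symplectic ensembles of random matrices. \emph{Comm. Pure Appl. Math.} 60, 2007.

\bibitem{DKM} M. Duits, A. Kuijlaars and M. Y. Mo. The Hermitian two matrix model with an even quartic potential. \emph{Mem. Amer. Math. Soc.} 217, 2012.

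\bibitem{DE} I. Dumitriu and A. Edelman. Matrix models for beta ensembles. \emph{J. Math. Phys.} 43, 2002.

\bibitem{ESY} L. Erd\H os, B. Schlein and H.-T. Yau. Universality of random matrices and local relaxation flow. \emph{Invent. Math.} 185, 2011.

\bibitem{FG} A. Figalli and A. Guionnet. Universality in several-matrix models via approximate transport maps. \emph{Acta Math.} 217, 2016.

\bibitem{GMS} A. Guionnet and \'E. Maurel-Segala. Combinatorial aspects of matrix models. \emph{ALEA} 1, 2006.

\bibitem{GS} A. Guionnet and D. Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18, 2009.

\bibitem{Jekel} D. Jekel. An elementary approach to free entropy theory for convex potentials. \emph{Anal. PDE} 13, 2020.

\bibitem{KRV} M. Krishnapur, B. Rider and B. Vir\'ag. Universality of the stochastic Airy operator. \emph{Comm. Pure Appl. Math.} 69, 2016.

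\bibitem{LR} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15, 2010.

\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem{Sh} M. Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. \emph{J. Math. Phys.} 55, 2014.

\end{thebibliography}

\end{document}
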